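\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{introthm}{Theorem}
\newtheorem*{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Symplectic manifolds without nondegenerate integrable systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that in every dimension $2n\geq 4$ there are closed symplectic manifolds which carry no integrable system with nondegenerate singularities. Examples include almost all linear symplectic tori and all smooth compact quotients of the complex ball. We also prove that a linear symplectic four-torus carries such a system precisely when it has a Lagrangian subtorus. The proof treats an integrable system as a singular torus fibration with a self-crossing divisor, and deforms this fibration without regard to the symplectic form.
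\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Fibrations and integrability}
Away from its singular fibres, an integrable system on a closed symplectic manifold is a fibration by Lagrangian tori. What this tells us about the manifold depends on which singular fibres are allowed. If there is no restriction we learn nothing, since every symplectic manifold has a smooth integrable system \cite{Fo}. Many projective manifolds also have continuous ones coming from toric degenerations \cite{HK}. If only elliptic and focus--focus singularities occur, we learn a great deal: in dimension four, Leung and Symington \cite{LS} found a short list of possible manifolds.

Cavalcanti, Klaasse and Witte \cite{CKW} study singularities of this second kind apart from the symplectic form. They regard a semi-toric moment map as a singular torus fibration whose elliptic points form a self-crossing divisor. Once the integral affine structure of the base is set aside, the fibration can be modified by connected sums and singularity trades, and they use this freedom to build generalized complex structures. We consider similar fibrations which also have hyperbolic singularities, and modify them in a different way to prove a nonexistence result.

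\subsection{Nondegenerate systems}
The analogues of Morse functions among integrable systems are the \emph{nondegenerate} ones. Their singularities are products of elliptic, hyperbolic and focus--focus blocks, and they are the main subject of the topological theory of integrable systems \cite{BF,Zu}. Every closed surface has one, namely a Morse function. In higher dimensions there is the following basic question; see \cite{Fo} and the problem lists \cite{BIKO,BMMT} for the circle of problems to which it belongs.

\begin{question}
Does every closed symplectic manifold admit a nondegenerate integrable system?
\end{question}

The classical obstructions to integrability concern a given energy level \cite{BF} or a given kind of Hamiltonian, such as a geodesic flow \cite{Ta}. We know of no earlier obstruction which applies to the symplectic manifold itself once hyperbolic blocks are allowed. These blocks add much flexibility. For instance, products of surfaces of higher genus have nondegenerate systems, so neither asphericity nor positive simplicial volume is an obstruction.

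\subsection{Results}
We answer the question in the negative in every dimension $2n\geq4$.

\subsubsection*{Obstruction}
Let $\Gamma$ be a torsion-free group and $\kappa\in H^2(\Gamma;\R)$. Two commuting elements $g,h$ define a torus in $B\Gamma$, and we write $\kappa(g,h)$ for the value of $\kappa$ on it. We call $(\Gamma,\kappa)$ \emph{anisotropic} if for every $g\neq1$ the subgroup
\[
C_\kappa(g)=\{h\in\Gamma : gh=hg,\ \kappa(g,h)=0\}
\]
is cyclic. This holds for every $\kappa$ if $\Gamma$ is a torsion-free hyperbolic group, and for almost every $\kappa$ if $\Gamma=\Z^{2n}$.

\begin{introthm}[Theorem~\ref{th:main}]
Let $(M^{2n},\omega)$ be a closed symplectic manifold with $n\geq2$. Suppose that $[\omega]=u^*\kappa$ for a map $u\colon M\to B\Gamma$ and an anisotropic pair $(\Gamma,\kappa)$. Then $M$ admits no nondegenerate integrable system.
\end{introthm}

The main difficulty lies in dimension four, at fibres containing hyperbolic--hyperbolic points. Under a non-splitting hypothesis, Zung \cite{Zu} showed that such a fibre is a product up to a finite cover. We make no such hypothesis, so many branches of the divisor may meet one fibre in many directions. We slide these branches into general position. The resulting map need not be an integrable system, but it is sufficient to compute the image of the fundamental class.

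\subsubsection*{Singularity trades}
In the other direction, we trade the degenerate folds of a map built from a Lagrangian fibration for elliptic and hyperbolic singularities. This shows that the obstruction is sharp for four-tori.

\begin{introthm}[Theorem~\ref{th:torus}]
A linear symplectic four-torus admits a nondegenerate integrable system if and only if it contains a Lagrangian subtorus.
\end{introthm}

\subsubsection*{Examples}
The obstruction applies to familiar K\"ahler manifolds.

\begin{introthm}[Corollary~\ref{cor:examples}]
For $n\geq2$, there is no nondegenerate integrable system on $T^{2n}$ with almost any linear symplectic form, nor on a compact quotient of the complex $n$-ball by a torsion-free lattice with any symplectic form.
\end{introthm}

\subsection*{Organisation of the paper}
Section~\ref{sec:fib} recalls the normal forms and describes the divisor and the fibres. Section~\ref{sec:crit} gives a criterion for the fundamental class to vanish in $B\Gamma$. In Section~\ref{sec:slide} we separate the branches of the divisor, and in Section~\ref{sec:obs} we prove the obstruction. Section~\ref{sec:ex} contains the singularity trade and the examples.

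\section{Liouville fibrations and their divisors}\label{sec:fib}
In this section we collect the facts about nondegenerate systems that we need. We allow the integrals to be defined only near each fibre, because this property passes to the divisor.

\subsection{Normal forms}
An \textbf{integrable system} on $(M^{2n},\omega)$ is a smooth map $F\colon M\to\R^n$ whose components Poisson commute and which is a submersion on a dense set. For $\ell\in\g=(\R^n)^*$, let $X_\ell$ be the Hamiltonian vector field of $\ell\circ F$. These fields define a local action of $\g$. Let $L_p$ be their span at $p$. A singular point $p$ is \textbf{nondegenerate} if the linearisations of those $X_\ell$ which vanish at $p$ span a Cartan subalgebra of $\mathfrak{sp}(L_p^\omega/L_p)$. The system is nondegenerate if all its singular points are.

\begin{theorem}[Eliasson \cite{El}, see also \cite{MZ}]\label{th:normal}
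Around each point $p$ of a nondegenerate system there are Darboux coordinates and a map $q=(q_1,\dots,q_n)$, made of blocks of the types
\begin{itemize}
\item regular, $q_j=y_j$;
\item elliptic, $q_j=x_j^2+y_j^2$;
\item hyperbolic, $q_j=x_jy_j$;
\item focus--focus, $q_j=x_jy_j+x_{j+1}y_{j+1}$ and $q_{j+1}=x_jy_{j+1}-x_{j+1}y_j$,
\end{itemize}
such that the Hamiltonian vector fields of $F$ and of $q$ span the same subspace at every point. If there is no hyperbolic block, then $F=\Phi\circ q$ for a local diffeomorphism $\Phi$.
\end{theorem}

With hyperbolic blocks $F$ need not be a function of $q$. The following estimate will serve instead.

\begin{lemma}\label{lem:est}
In such a chart, $F=F(p)+\Lambda q+O(|q|^{3/2})$ for an invertible matrix $\Lambda$. In particular the level set through $p$ is locally $\{q=0\}$, and along it $dF=\Lambda\,dq$.
\end{lemma}
\begin{proof}
Shrink the chart to a polydisc. The map $F$ is constant on the components of the level sets of $q$. Each component contains a point where $x_j=0$ in the regular blocks and the coordinates of the singular blocks are $O(|q|^{1/2})$. Evaluate the Taylor expansion of $F$ at this point. As $F$ commutes with $q$, the expansion has no linear terms in the singular coordinates, and its terms which are quadratic in them are combinations of the $q_j$. Nondegeneracy says that $\Lambda$ is invertible.
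\end{proof}

\begin{definition}
A \textbf{Liouville fibration} of a closed symplectic manifold is a partition into compact connected sets, the \textbf{fibres}, with the following property. Each fibre has a saturated open neighbourhood carrying a nondegenerate integrable system, and the components of the level sets of this system are the fibres.
\end{definition}

A nondegenerate integrable system on a closed manifold defines a Liouville fibration.

\subsection{The divisor}
The \textbf{divisor} of a Liouville fibration is the closure of the set of singular points of corank one. In a chart it is the union of the \textbf{branches} $\{x_j=y_j=0\}$, one for each elliptic or hyperbolic block. It is therefore the image of a symplectic immersion $W\to M$ with normal crossings, where $W$ is closed, of dimension $2n-2$, and possibly empty.

\begin{lemma}\label{lem:divisor}
The components of the preimages of the fibres form a Liouville fibration of $W$.
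\end{lemma}
\begin{proof}
Let $A$ be such a component, and let $F$ be a system defined near the corresponding fibre. At a point of $A$ on the $j$-th branch there is $\ell_A\in\g$, unique up to scale, such that $\ell_A\circ\Lambda q$ is a nonzero multiple of $q_j$. By Lemma~\ref{lem:est}, the line $\R\ell_A$ consists of those $\ell$ for which $X_\ell$ vanishes on $A$ near that point. It is therefore constant along $A$.

Arrange that $f_n=\ell_A\circ F$. The flows preserve $W$, so $f_1,\dots,f_n$ commute on $W$. Near $A$, the functions $f_1,\dots,f_{n-1}$ form a nondegenerate system on $W$, whose normal form is obtained by deleting the $j$-th block. Its level sets are locally finite unions of orbits, so $f_n$ is constant on their components. Since $A$ is compact, the components close to $A$ are compact, and they are members of the given partition.
\end{proof}

\subsection{Fibres in dimension four}

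\begin{lemma}\label{lem:fibres}
Each fibre $N$ of a Liouville fibration of a four-manifold is one of the following:
\begin{enumerate}
\item a torus;
\item a point, a circle, or a graph whose vertices are elliptic--hyperbolic points;
\item a union of hyperbolic circles, focus--focus points and open annuli, where all ends of annuli at a given circle cover it with the same degree up to sign, and two ends meet at each focus--focus point;
\item a union of hyperbolic--hyperbolic points, hyperbolic arcs and open polygons.
\end{enumerate}
In particular $[\omega]$ vanishes on $N$.
\end{lemma}
We call the fibres in (4) \textbf{polygonal}. There are finitely many, because hyperbolic--hyperbolic points are isolated.
\begin{proof}
The points with an elliptic block form an open and closed subset of $N$. If it is nonempty, the local models give (2). Otherwise cut $N$ along its singular set, turning each focus--focus point into two boundary circles. The resulting \emph{faces} are compact surfaces with corners. Their interiors are orbits, hence planes, cylinders or tori.

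Suppose that a face has a corner. By Lemma~\ref{lem:est}, the action near the corner is $(s_1,s_2)\mapsto(e^{-t_1}s_1,e^{-t_2}s_2)$ with $s_1,s_2>0$. So a quadrant of $\g$ injects into the orbit. There can then be no nonzero period, and the face is a polygon. All faces along an arc ending at a hyperbolic--hyperbolic point have corners. By connectedness, if there is such a point we are in case (4).

A face next to a focus--focus point contains a periodic trajectory. A disc bounded by a hyperbolic circle would carry a nowhere zero field $X_\ell$ tangent to its boundary, which is impossible. So in the remaining singular case all faces are annuli. The four sheets along a hyperbolic circle are cyclically ordered by the orientation of the normal bundle of $W$. They are alternately attracted and repelled by the field $X_\ell$ which vanishes on the circle. Their monodromy is thus trivial or a half turn, which gives (3).

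Finally, $N$ is a finite complex of dimension at most two whose faces are Lagrangian.
\end{proof}

\section{A vanishing criterion}\label{sec:crit}
Throughout Sections~\ref{sec:crit} and~\ref{sec:slide}, $(M,\omega)$ is closed and has a Liouville fibration, $(\Gamma,\kappa)$ is anisotropic, and $u\colon M\to B\Gamma$ satisfies $u^*\kappa\in\R[\omega]$.

The \textbf{group} of a connected complex or open set mapping to $M$ is the image of its fundamental group in $\Gamma$, up to conjugacy. We call it \textbf{null} if this group is trivial and \textbf{cyclic} if this group is cyclic, possibly trivial. An arbitrary connected subset of $M$ is null or cyclic if it lies in a connected open set with that property. For compact polyhedra in $M$ the two definitions agree. We will often use that a torsion-free virtually cyclic group is cyclic.

\subsection{Commuting subgroups}
The group of a Lagrangian torus is abelian and $\kappa$ vanishes on its pairs of elements. It is therefore trivial or contained in some $C_\kappa(g)$. So \emph{Lagrangian tori are cyclic}. The next lemma extends this observation. Commuting subgroups are used in a similar way by Kotschick and L\"oh \cite{KL}.

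\begin{lemma}\label{lem:commute}
Let $\dim M=4$, and let $C$ be a connected finite complex which maps to a fibre and is not cyclic.
\begin{enumerate}
\item If $P,Q\subset\pi_1(C)$ commute with each other and $PQ$ has finite index, then exactly one of $P,Q$ has trivial image in $\Gamma$.
\item Suppose that $C$ is obtained from disjoint circles and points by attaching annuli, and that all ends at a given circle cover it with the same nonzero degree up to sign. Then all the circles are null.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Write $\bar P,\bar Q$ for the images. They are not both trivial, since $C$ is not cyclic. Suppose that $1\neq a\in\bar P$ and $1\neq b\in\bar Q$. Commuting elements of $\pi_1(C)$ define a torus in $C$, on which $\kappa$ vanishes by Lemma~\ref{lem:fibres}. Hence $\bar Q\subset C_\kappa(a)$ and $\bar P\subset C_\kappa(b)$. In particular $\bar P$ is cyclic, so it also lies in $C_\kappa(a)$. Then $\bar P\bar Q$ is cyclic, and so is the group of $C$, a contradiction.

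(2) By van Kampen's theorem the core $z$ of an annulus generates a normal subgroup, and each circle has a nonzero power conjugate to $z$. Apply (1) to $P=\langle z\rangle$ and to the centraliser $Q$ of $z$, which has index at most two. Since $P\subset Q$, it is $P$ that has trivial image. The circles are null because $\Gamma$ is torsion-free.
\end{proof}

\subsection{Cutting sets}
We now consider fibrations which are merely continuous. A \emph{continuum} is a compact connected set.

\begin{definition}\label{def:cut}
A partition of $M$ into continua has \textbf{rank $m$} if $M$ is a finite union of compact saturated sets, on each of which the members are the components of the level sets of a continuous map to $\R^m$. A closed set $Z\subset M$ is a \textbf{cutting set} for the partition if for every member $K$:
\begin{itemize}
\item[(a)] every continuum in $K\setminus Z$ is cyclic;
\item[(b)] every continuum in $K\cap Z$ is null.
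\end{itemize}
\end{definition}

The following is a variant of the nerve argument in Gromov's vanishing theorem \cite{Gr}.

\begin{proposition}\label{prop:vanish}
If a partition of rank $m$ has a cutting set, then $u_*\colon H_k(M;\Z)\to H_k(\Gamma;\Z)$ is zero for $k>m+1$.
\end{proposition}
\begin{proof}
The quotient $\pi\colon M\to R$ by the partition is a compact metrisable space. It is a finite union of closed sets which map to $\R^m$ with totally disconnected fibres. Hence $\dim R\leq m$, by Hurewicz's theorem on dimension-lowering maps and the sum theorem \cite{HW}. Fix metrics on $M$ and $R$.

There is $r>0$ such that every connected set within distance $r$ of $Z$ whose image in $R$ has diameter at most $r$ is null. Otherwise a sequence of counterexamples would have a Hausdorff limit contradicting (b). In the same way (a) gives $r'\in(0,r)$ such that every connected set at distance at least $r/2$ from $Z$ whose image has diameter at most $r'$ is cyclic.

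Choose a map $p\colon R\to Y$ to a finite complex of dimension at most $m$ whose fibres have diameter less than $r'$. Put $h=\max(0,r-d(\cdot,Z))$, with $h=0$ if $Z$ is empty, and consider
\[
(p\circ\pi,h)\colon M\to Y\times[0,r].
\]
Triangulate the target finely, with $Y\times\{0\}$ as a full subcomplex. Cover $M$ by finitely many components of the preimages of the open stars of the vertices. Those belonging to vertices in $Y\times\{0\}$ are cyclic, and all others are null. Every simplex of dimension $m+1$ has a vertex of the second kind.

Let $\tilde M\to M$ be the $\Gamma$-covering induced by $u$. Cover $\tilde M$ by the components of the preimages of these sets, and let $\mathcal N$ be the nerve. It has dimension at most $m+1$, and $\Gamma$ acts on it without inversions. The stabilisers of simplices are cyclic, and they are trivial in dimension $m+1$. A partition of unity gives an equivariant map $\tilde M\to\mathcal N$, so $u$ factors up to homotopy through $\mathcal N\times_\Gamma E\Gamma$. In the spectral sequence
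\[
E^1_{ij}=\bigoplus_{\text{orbits of $i$-simplices }s}H_j(\Gamma_s;\Z)\ \Longrightarrow\ H_{i+j}(\mathcal N\times_\Gamma E\Gamma;\Z),
\]
all terms with $i+j>m+1$ vanish.
\end{proof}

\section{Separating the branches of the divisor}\label{sec:slide}
In this section $\dim M=4$. We fix a polygonal fibre $N$ and a system $F$ near it with $F(N)=0$. Our goal is to deform $F$ near $N$ to a map for which a cutting set can be found.

\subsection{Resolutions}
The components of the preimage of $N$ in $W$ are four-valent graphs, which we call \textbf{spines}. For each spine $A$ fix a functional $\ell_A$ as in the proof of Lemma~\ref{lem:divisor}. Two branches pass through each vertex of $N$, and their functionals are independent. So each spine is embedded in $N$. Moreover \textbf{parallel} spines, meaning those with proportional functionals, are disjoint.

Let $H_A$ be a small neighbourhood of $A$ in $W$. Along $A$, the Hessian of $\ell_A\circ F$ on the normal bundle of $H_A$ has signature $(1,1)$. Choose a positive and a negative line subbundle and extend them over $H_A$. They sweep out small compact hypersurfaces $D_A^+,D_A^-\supset H_A$, which we take to be the two diagonals $\{x_j=\pm y_j\}$ near the vertices. Each meets $N$ exactly in $A$. Each divides the four sheets of $N$ along $A$ into two pairs, where a pair consists of one sheet attracted and one sheet repelled by $X_{\ell_A}$. By Lemma~\ref{lem:est} and compactness,
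\begin{equation}\label{eq:side}
\pm\,\ell_A(F)\geq-c_0|F|^{3/2}\quad\text{on }D_A^\pm\text{ near }A,
\end{equation}
for some constant $c_0$.

\begin{definition}
A \textbf{state} is a function $\sigma$ from the set of spines to $\{+,-,0\}$. A spine $A$ is \textbf{active} if $\sigma(A)=0$ and \textbf{resolved} otherwise. Cut a neighbourhood of $N$ open along $D_A^{-\sigma(A)}$ for every resolved $A$. We denote the result by $M_\sigma$, and the preimage of $N$ in it by $N_\sigma$. A state $\tau$ \textbf{refines} $\sigma$ if it agrees with $\sigma$ on the spines which $\sigma$ resolves. A state is \textbf{admissible} if it has at most two active spines, or if all its active spines are parallel.
\end{definition}

Near a vertex, $N$ is the product of two crosses $\{x_jy_j=0\}$. Resolving a spine through that vertex replaces the cross normal to it by two bent lines.

The proof of the next lemma combines the fans of Zung and Minh \cite{ZM} with the parallelogram tilings of de Bruijn \cite{dB}.

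\begin{lemma}\label{lem:tori}
If $\tau$ resolves all spines, then every component $T$ of $N_\tau$ is a torus. The preimage in $T$ of a spine is a union of disjoint essential simple closed curves. If the curves of two spines cross in $T$, then together they cut $T$ into quadrilaterals.
\end{lemma}
\begin{proof}
The component $T$ is a closed surface tiled by polygons of $N$, with four at each vertex. For a side $e$ of a polygon $P$, lying in the spine $A$, let $v_e=\pm\ell_A$ be the vector whose flow pushes $P$ towards $e$.

Identify the interior of $P$ with $\g$ by the action. A small neighbourhood of the corner between the sides $e$ and $e'$ is then a translate of the cone spanned by $v_e$ and $v_{e'}$. These neighbourhoods are disjoint, so the cones have disjoint interiors. The two cones at the ends of $e$ lie on opposite sides of $\R v_e$, since they move points of $e$ in opposite directions. So the cones of $P$ fill the plane exactly once. The polygon on the other side of $e$ in $T$ has the vector $-v_e$.

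Now take the cell decomposition dual to the tiling. Identify the cell around a crossing of $A$ and $B$ with the parallelogram spanned by $\ell_A$ and $\ell_B$, in such a way that its angles are the four corresponding cones. These parallelograms are glued by translations, and the total angle at the centre of each polygon is $2\pi$. So $T$ has a flat metric with trivial linear holonomy, and is a torus.

A curve of $A$ runs through parallelograms, joining the midpoints of the sides parallel to $\ell_A$. We orient it so that the closed one-form $\det(\ell_A,\cdot)$ is positive on it. This shows that it is essential. With these orientations all crossings of $A$ with $B$ have the same sign, so the curves form no bigons. Two intersecting systems of disjoint essential curves on a torus which form no bigons cut it into quadrilaterals.
\end{proof}

\subsection{The groups of admissible resolutions}
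Let $C$ be a component of $N_\sigma$. A \textbf{strand} of $C$ is a component of the preimage in $C$ of an active spine.

\begin{lemma}\label{lem:strands}
Let $\sigma$ be admissible, and let $C$ be a component of $N_\sigma$ which is not cyclic.
\begin{enumerate}
\item The null strands of $C$ are pairwise disjoint. If one strand of a spine in $C$ is null, then all its strands in $C$ are.
\item If all spines with null strands in $C$ are resolved, with any signs, then all resulting components over $C$ are cyclic.
\item If $\tau$ refines $\sigma$ and $C'$ is a component of $N_\tau$ over $C$ which is not cyclic, then the null strands of $C'$ map into null strands of $C$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose first that no two strands of $C$ cross. Then the strands are circles, and by Lemma~\ref{lem:tori} they cut $C$ into annuli. As in Lemma~\ref{lem:fibres}, the monodromy of the four sheets along each circle is trivial or a half turn. By Lemma~\ref{lem:commute}(2), all strands are null. This gives (1) and (3). Resolving them produces tori, whose groups are cyclic because $\kappa$ vanishes on them. This gives (2).

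Now suppose that two strands cross. Then there are exactly two active spines, $A$ and $B$. Resolve both of them temporarily, and consider the tori over $C$. In a torus containing a crossing of $A$ with $B$, every curve of $A$ or $B$ contains one. So every torus which is joined to it along a strand contains a crossing too. By connectedness and Lemma~\ref{lem:tori}, the strands cut all of $C$ into quadrilaterals.

Thus $C$ is a square complex whose links are complete bipartite graphs. Its universal cover is therefore a product of trees $T_A\times T_B$ \cite{Wi}, in which the strands of $A$ lift to the trees $T_A\times\{w\}$ and those of $B$ to the trees $\{v\}\times T_B$.

The four sheets along a strand of $B$ are cyclically ordered by the orientation of the normal bundle of $H_B$. At a crossing they correspond to the four edges of $A$. So the edges at each vertex of $T_A$ have a cyclic order, which is preserved by $\pi_1(C)$. The same holds for $T_B$. An automorphism of such a tree which preserves the cyclic orders is determined by the image of one oriented edge.

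Let $P_A\subset\pi_1(C)$ be the subgroup acting trivially on $T_B$, and define $P_B$ symmetrically. By the last paragraph, $P_A$ has finite index in the stabiliser of each $T_A\times\{w\}$. This stabiliser is the fundamental group of a strand, so $P_A$ acts cocompactly on $T_A$. Likewise $P_B$ acts cocompactly on $T_B$. The two groups commute, and $P_AP_B$ has finite index because it acts cocompactly on the product.

By Lemma~\ref{lem:commute}(1), exactly one of them, say $P_B$, has trivial image. As $\Gamma$ is torsion-free, all strands of $B$ are null, whereas no strand of $A$ is. This proves (1).

If we resolve $B$, each component over $C$ is covered by $l\times T_B$ for a line $l\subset T_A$. The deck transformations which fix $l$ pointwise lie in the fundamental group of a strand of $B$, so they have trivial image. The group of the component is then a quotient of a subgroup of the infinite dihedral group, and so it is cyclic. This proves (2).

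In (3), the spine $B$ must remain active by (2). Either $A$ also remains active and $C'=C$, or all strands of $C'$ belong to $B$. The claim holds in both cases.
\end{proof}

\subsection{The deformation}
Choose a compact neighbourhood $V$ of $N$ with $V\cap F^{-1}(0)=N$, and put $U=\{x\in V:|F(x)|\leq\delta\}$. For small $\delta$ this is a compact saturated neighbourhood of $N$, and it shrinks to $N$ as $\delta\to0$.

\begin{proposition}\label{prop:slide}
For small $\delta$ there are a continuous map $F'\colon U\to\R^2$ and a closed set $Z_U\subset U$ such that:
\begin{enumerate}
\item $F'=F$ where $|F|\geq\delta/2$, and $|F'|<\delta$ where $|F|\leq\delta/2$;
\item conditions (a) and (b) of Definition~\ref{def:cut} hold for $Z_U$ and the components of the level sets of $F'$;
\item $Z_U$ contains the singular points of all non-cyclic fibres in $U\cap\{|F|=\delta\}$.
\end{enumerate}
\end{proposition}
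\begin{proof}
\emph{Step 1: the states.} Choose numbers $s_A$ so that the affine lines $\{\ell_A=s_A\}$ are distinct and no three of them meet. For $\eps,\eta>0$ and $c\in\R^2$, define a state $\sigma_c$ by
\[
\sigma_c(A)=\pm\quad\text{if}\quad\pm\bigl(\ell_A(c)-\eps s_A\bigr)>\eta(|c|+\eps),
\]
and $\sigma_c(A)=0$ otherwise. The states at points close to $c$ refine $\sigma_c$.

The inequalities are homogeneous in $(c,\eps)$, so we may view them on the compact set $\{|c|+\eps=1,\ \eps\geq0\}$. For small $\eta$, the lines of the spines active at any one point then have a common point, possibly at infinity. Hence every $\sigma_c$ is admissible. If two non-parallel spines are active, then $|c|\leq c_1\eps$ for a constant $c_1$. We fix such an $\eta$.

\emph{Step 2: the map.} At most two spines pass through any point, and then their functionals are independent. So a partition of unity gives a continuous map $G$ from a neighbourhood of $N$ to $\R^2$ with $\ell_A(G)=s_A$ on $D_A^\pm$ near $A$, for all $A$. Let $\beta$ be a continuous function with values in $[0,1]$, equal to $1$ on $[0,\delta/4]$ and to $0$ on $[\delta/2,\infty)$. Put
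\[
F'=F+\eps\,\beta(|F|)\,G.
\]
For $\eps\ll\delta$ this satisfies (1).

Let $x\in U\cap D_A^\pm$ and $c=F'(x)$. Using \eqref{eq:side} and $1-\beta(|F|)\leq4|F|/\delta$, we obtain
\[
\pm\bigl(\ell_A(c)-\eps s_A\bigr)\geq-c_2\bigl(\delta^{1/2}+\eps/\delta\bigr)|F(x)|,\qquad |F(x)|\leq|c|+c_2\eps,
\]
where $c_2$ is independent of $\delta$ and $\eps$. Take $\delta$ small and then $\eps/\delta$ small, with $c_1\eps<\delta$. The first right-hand side is then at least $-\eta(|c|+\eps)$. Therefore \emph{the level set $F'^{-1}(c)$ misses $D_A^{-\sigma_c(A)}$ for every spine $A$ resolved by $\sigma_c$}. We may regard it as a subset of the interior of $M_{\sigma_c}$.

\emph{Step 3: the cutting set.} For each of the finitely many states $\sigma$, the components of $N_\sigma$ have disjoint neighbourhoods in $M_\sigma$ with the same groups as the components. The strands also have neighbourhoods with the same groups as the strands, and these can be taken disjoint for disjoint strands. For small $\delta$, the preimage of $U$ in $M_\sigma$ lies in the neighbourhoods of the components. For active $A$, the preimage of $U\cap D_A^+$ is compact and lies in the neighbourhoods of the strands of $A$. So it makes sense to say that a point is \emph{near} a given component or strand. For small $\delta$ this is compatible with refinement of states.

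Let $Z_U$ be the set of $x\in U$ for which, with $c=F'(x)$, there is a spine $A$ such that:
\begin{itemize}
\item $A$ is active for $\sigma_c$ and $x\in D_A^+$;
\item the component $C$ of $N_{\sigma_c}$ near $x$ is not cyclic;
\item the strand of $A$ near $x$ is null.
\end{itemize}

To see that $Z_U$ is closed, let $x_k\in Z_U$ converge to $x$, and put $c=F'(x)$. Passing to a subsequence, we may assume that the spine $A$, the state $\tau$ and the strand belonging to $x_k$ do not depend on $k$. Then $\tau$ refines $\sigma_c$, so $A$ is active for $\sigma_c$. For large $k$ the points $x_k$ and $x$ are near the same strand of $A$ in $N_{\sigma_c}$. Its component is not cyclic, and the strand is null by Lemma~\ref{lem:strands}(3). Hence $x\in Z_U$.

Let $K$ be a continuum in $F'^{-1}(c)$. It is near a single component $C$ of $N_{\sigma_c}$. If $K\subset Z_U$, then by Lemma~\ref{lem:strands}(1) it is near a single null strand, so it is null. Now suppose that $K$ misses $Z_U$. If $C$ is cyclic, so is $K$. If not, Lemma~\ref{lem:strands}(1) shows that $K$ misses $D_B^+$ for every spine $B$ with null strands in $C$. It then lifts to the resolution of these spines with sign $-$, and is cyclic by Lemma~\ref{lem:strands}(2). This proves (2).

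Finally, let $x$ be a singular point of a non-cyclic fibre with $|F|=\delta$. It lies in some $H_A\subset D_A^+\cap D_A^-$, so $A$ is active by Step 2. The component near $x$ is not cyclic, since the whole fibre is near it. As $\delta>c_1\eps$, all active spines are parallel, so all strands of this component are null by the first case in the proof of Lemma~\ref{lem:strands}. This proves (3).
\end{proof}

\section{The obstruction}\label{sec:obs}
We first assemble the local results in dimension four, and then use the divisor to reduce the general case to this one.

\begin{theorem}\label{th:four}
Let $(M^4,\omega)$ be a closed symplectic manifold with a Liouville fibration. Let $(\Gamma,\kappa)$ be anisotropic, and let $u\colon M\to B\Gamma$ satisfy $u^*\kappa\in\R[\omega]$. Then $u_*[M]=0$ in $H_4(\Gamma;\Z)$.
\end{theorem}
\begin{proof}
Apply Proposition~\ref{prop:slide} to each polygonal fibre, using disjoint neighbourhoods $U$. Inside each $U$, replace the fibres by the components of the level sets of $F'$. By part (1) of that proposition this does not affect the fibres with $|F|=\delta$, and we obtain a partition of $M$ of rank two.

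Let $M_0$ be the complement of the open sets $U\cap\{|F|<\delta\}$. Let $Z_0\subset M_0$ consist of the points which have a hyperbolic block and lie on a non-cyclic fibre. Both conditions are closed, so $Z_0$ is closed. We claim that $Z=Z_0\cup\bigcup Z_U$ is a cutting set.

By part (3) of the proposition, $Z\cap U=Z_U$. So the members inside the sets $U$ satisfy (a) and (b). Any other member is a fibre $N$ which is not polygonal. If it is cyclic, it misses $Z$ and there is nothing to prove. Otherwise there are two cases, by Lemma~\ref{lem:fibres}.

If $N$ is a graph, then $Z\cap N$ is its set of vertices, and the complement is a union of arcs. If $N$ is as in case (3) of that lemma, then $Z\cap N$ is the union of the hyperbolic circles. These are null by Lemma~\ref{lem:commute}(2). Each component of their complement is a chain of annuli joined at focus--focus points, and so has cyclic fundamental group.

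The claim follows, and Proposition~\ref{prop:vanish} with $m=2$ proves the theorem.
\end{proof}

\begin{theorem}\label{th:main}
Let $(M^{2n},\omega)$ be a closed symplectic manifold with $n\geq2$. Suppose that $[\omega]=u^*\kappa$ for a map $u\colon M\to B\Gamma$ and an anisotropic pair $(\Gamma,\kappa)$. Then $M$ has no Liouville fibration. In particular it admits no nondegenerate integrable system.
\end{theorem}
\begin{proof}
Since $\langle\kappa^n,u_*[M]\rangle=\int_M\omega^n>0$, we have $u_*[M]\neq0$. For $n=2$ the result is now Theorem~\ref{th:four}. Let $n>2$, assume the result in dimension $2n-2$, and suppose that $M$ has a Liouville fibration.

If the divisor is nonempty, then $W$ is a closed symplectic manifold of dimension $2n-2$ whose symplectic class is pulled back from $\kappa$. It has a Liouville fibration by Lemma~\ref{lem:divisor}, contrary to the induction hypothesis.

So only regular and focus--focus blocks occur. By Theorem~\ref{th:normal}, the local systems $F$ are then open maps, and every point has arbitrarily small charts in which their level sets are connected. Cover a fibre $N$ by finitely many such charts, and let $c$ be a regular value close to $F(N)$. Every loop in $N$ can be followed, one chart at a time, by a loop in a fixed component of $F^{-1}(c)$ which is homotopic to it in $M$. That component is a Lagrangian torus, so it is cyclic, and hence so is $N$.

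Thus the empty set is a cutting set for the fibration, which has rank $n$. As $2n>n+1$, Proposition~\ref{prop:vanish} gives $u_*[M]=0$, a contradiction.
\end{proof}

\section{Examples}\label{sec:ex}
In this section we settle the case of linear four-tori, give examples in all dimensions, and discuss the limits of the method.

\subsection{Trading folds on the four-torus}
If $y_1,y_2$ are angles on the base of a Lagrangian fibration $T^4\to T^2$, then $(\cos y_1,\cos y_2)$ is an integrable system with degenerate folds. We replace each fold by a pendulum, as in the classical perturbation of a resonance. The base coordinates must first be adjusted so that the pendula commute.

\begin{theorem}\label{th:torus}
A linear symplectic four-torus admits a nondegenerate integrable system if and only if it contains a Lagrangian subtorus.
\end{theorem}
\begin{proof}
If there is no Lagrangian subtorus, then $\omega$ is nonzero on every rank two sublattice of $\Z^4$. So $(\Z^4,[\omega])$ is anisotropic and Theorem~\ref{th:main} applies.

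Conversely, choose angle coordinates $x_1,x_2,y_1,y_2\in\R/2\pi\Z$ in which the Lagrangian subtorus is $\{y=0\}$. Then $\{y_1,y_2\}=0$ and the constant matrix $(\{x_i,y_j\})$ is invertible. Rational directions are dense, so there are independent integer combinations $\phi_1,\phi_2$ of $x_1,x_2$ with
\[
\{\phi_1,y_2\}=a\{\phi_1,y_1\},\qquad\{\phi_2,y_1\}=b\{\phi_2,y_2\},
\]
where $a$ and $b$ are as small as we please. Fix a smooth $2\pi$-periodic function $\psi$ with $\psi'=1$ within distance $1/2$ of $\pi\Z$, and put
\[
t_1=y_1-b\,\psi(y_2),\qquad t_2=y_2-a\,\psi(y_1).
\]
For small $a,b$ these are commuting angle coordinates on the base with $|t_i-y_i|<1/4$.

Let $\Omega_i$ be the set where $t_i$ is within $1/4$ of $\pi\Z$. On $\Omega_1$ we have $\{\phi_1,t_2\}=0$ and $\{\phi_1,t_1\}\neq0$, and symmetrically on $\Omega_2$. On $\Omega_1\cap\Omega_2$ the bracket $\{t_2,\phi_2\}$ is a nonzero constant. Replacing $\phi_1$ by $\phi_1+\lambda\psi(t_2)$ for a suitable constant $\lambda$, we arrange in addition that $\{\phi_1,\phi_2\}=0$ on $\Omega_1\cap\Omega_2$.

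Let $\chi$ be a $\pi$-periodic bump function, equal to $1$ near $\pi\Z$ and supported in $(-1/4,1/4)+\pi\Z$. For small $\eps>0$ the function
\[
h(t,\phi)=\cos t+\eps\chi(t)\cos\phi
\]
is Morse, with critical points where $\sin t=\sin\phi=0$. Put $f_i=h(t_i,\phi_i)$. Outside $\Omega_i$ this depends only on $t_i$, so the brackets above give $\{f_1,f_2\}=0$ everywhere.

The functions $t_1,\phi_1,t_2,\phi_2$ are local coordinates, so a point is singular only if some $df_i$ vanishes there. Say $df_1=0$. The Hamiltonian vector fields of $t_1$ and $\phi_1$ span a symplectic plane $E_1$. The Hessian of $f_1$ is nondegenerate on $E_1$ and has kernel $E_1^\omega$. If $df_2\neq0$, then the Hamiltonian vector field of $f_2$ lies in $E_1^\omega$, and the point is nondegenerate of rank one. If $df_2=0$, then the corresponding plane $E_2$ equals $E_1^\omega$, and the point is nondegenerate of rank zero.
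\end{proof}

\subsection{Main class of examples}

\begin{corollary}\label{cor:examples}
The following closed symplectic manifolds admit no nondegenerate integrable system:
\begin{enumerate}
\item $T^{2n}$, $n\geq2$, with any symplectic form whose class is nonzero on every two-dimensional subtorus; this includes all linear forms outside countably many hyperplanes;
\item aspherical manifolds of dimension at least four with hyperbolic fundamental group, with any symplectic form; this includes compact quotients of the complex $n$-ball, $n\geq2$, by torsion-free lattices;
\item closed symplectic submanifolds of dimension at least four of the manifolds in (1) and (2);
\item symplectic four-manifolds with a map of nonzero degree to a closed oriented negatively curved four-manifold.
\end{enumerate}
\end{corollary}
\begin{proof}
In a torsion-free hyperbolic group, the centraliser of a nontrivial element is cyclic. So (1)--(3) follow from Theorem~\ref{th:main}, and (4) follows from Theorem~\ref{th:four} with $\kappa=0$.
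\end{proof}

Ball quotients as in (2) exist in every dimension \cite{Bo}, so there are projective examples for all $n\geq2$.

\begin{example}
A linear form on $T^{2n}$ with rational periods splits it as a symplectic product of two-tori. A Morse function on each factor then gives a nondegenerate system. Hence, for $n\geq2$, the linear forms which admit such a system and those which do not are both dense. In particular, existence is not invariant under symplectic deformation.
\end{example}

\subsection{Limits of the method}

\begin{remark}[Products]
For a product of two surfaces of genus at least two, the fundamental group contains commuting free subgroups on which the product symplectic class pairs to zero. Such subgroups can be carried by a polygonal fibre. Anisotropy excludes exactly this in Lemma~\ref{lem:strands}.
\end{remark}

\begin{remark}[What remains open]
Our obstruction uses the fundamental group, and says nothing about simply connected manifolds. It also uses the normal forms of Theorem~\ref{th:normal}. We do not know whether the manifolds of Corollary~\ref{cor:examples} admit real analytic integrable systems with degenerate singularities.
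\end{remark}

\begin{thebibliography}{99}
\bibitem{BF} A. V. Bolsinov and A. T. Fomenko, \emph{Integrable Hamiltonian systems: geometry, topology, classification}, Chapman \& Hall/CRC, 2004.
\bibitem{BIKO} A. V. Bolsinov, A. M. Izosimov, A. Yu. Konyaev and A. A. Oshemkov, \emph{Algebra and topology of integrable systems: research problems} (Russian), Trudy Sem. Vektor. Tenzor. Anal. 28 (2012).
\bibitem{BMMT} A. Bolsinov, V. Matveev, E. Miranda and S. Tabachnikov, \emph{Open problems, questions and challenges in finite-dimensional integrable systems}, Philos. Trans. Roy. Soc. A 376 (2018).
\bibitem{Bo} A. Borel, \emph{Compact Clifford--Klein forms of symmetric spaces}, Topology 2 (1963), 111--122.
\bibitem{dB} N. G. de Bruijn, \emph{Algebraic theory of Penrose's non-periodic tilings of the plane}, Indag. Math. 43 (1981), 39--66.
\bibitem{CKW} G. R. Cavalcanti, R. L. Klaasse and A. Witte, \emph{Fibrations in semi-toric and generalized complex geometry}, arXiv:2012.13282.
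\bibitem{El} L. H. Eliasson, \emph{Hamiltonian systems with Poisson commuting integrals}, thesis, University of Stockholm, 1984.
\bibitem{Fo} A. T. Fomenko, \emph{Symplectic geometry}, second edition, Gordon and Breach, 1995.
\bibitem{Gr} M. Gromov, \emph{Volume and bounded cohomology}, Publ. Math. IH\'ES 56 (1982), 5--99.
\bibitem{HK} M. Harada and K. Kaveh, \emph{Integrable systems, toric degenerations and Okounkov bodies}, Invent. Math. 202 (2015), 927--985.
\bibitem{HW} W. Hurewicz and H. Wallman, \emph{Dimension theory}, Princeton University Press, 1941.
\bibitem{KL} D. Kotschick and C. L\"oh, \emph{Fundamental classes not representable by products}, J. London Math. Soc. 79 (2009), 545--561.
\bibitem{LS} N. C. Leung and M. Symington, \emph{Almost toric symplectic four-manifolds}, J. Symplectic Geom. 8 (2010), 143--187.
\bibitem{MZ} E. Miranda and N. T. Zung, \emph{Equivariant normal form for nondegenerate singular orbits of integrable Hamiltonian systems}, Ann. Sci. \'Ecole Norm. Sup. 37 (2004), 819--839.
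\bibitem{Ta} I. A. Taimanov, \emph{Topological obstructions to integrability of geodesic flows on non-simply-connected manifolds}, Math. USSR-Izv. 30 (1988), 403--409.
\bibitem{Wi} D. T. Wise, \emph{Complete square complexes}, Comment. Math. Helv. 82 (2007), 683--724.
\bibitem{Zu} N. T. Zung, \emph{Symplectic topology of integrable Hamiltonian systems, I: Arnold--Liouville with singularities}, Compositio Math. 101 (1996), 179--215.
\bibitem{ZM} N. T. Zung and N. V. Minh, \emph{Geometry of nondegenerate $\R^n$-actions on $n$-manifolds}, J. Math. Soc. Japan 66 (2014), 839--894.
\end{thebibliography}
\end{document}
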